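\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\allowdisplaybreaks
\numberwithin{equation}{section}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Mass}{\mathbf{M}}

\begin{document}
\title{Three-dimensional calibrated cones in $\R^5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a three-dimensional calibrated cone in $\R^5$ with a smooth embedded link is a plane. The calibration may be any bounded measurable closed form; equivalently, the cone minimizes mass among real currents. This completes the list of calibrated cones with smooth link in ambient dimensions up to five. It follows that the singular points of density less than two of a calibrated $n$-dimensional integral current of codimension two form a set of dimension at most $n-4$, which is empty when $n=3$.
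\end{abstract}


\maketitle

\section{Introduction}

Let $C$ be an oriented $n$-dimensional cone in $\R^m$ whose link is a smooth closed embedded submanifold of $\Sp^{m-1}$. We call $C$ calibrated if it minimizes mass among currents with real coefficients. By work of Federer (\cite{Fe}), this means that some bounded measurable closed form calibrates $C$, and also that every positive integer multiple of $C$ is area-minimizing. The form need not be continuous at the vertex. The class therefore contains the area-minimizing hypercones (e.g. \cite{BDG}) and the oriented cones satisfying Lawlor's criterion (\cite{La}), as well as the cones of the classical calibrated geometries (\cite{HL}).

It is natural to ask in which dimensions and codimensions such a cone can be singular. Two-dimensional area-minimizing cones are sums of complex lines by a theorem of Morgan (\cite{Mo}), and area-minimizing hypercones are flat in $\R^4$ by Almgren (\cite{Alm}) and up to $\R^7$ by Simons (\cite{Si}). Singular three-dimensional examples exist in $\R^6$ (\cite{HL}), and in large dimensions there are examples of codimension two that are not complex (\cite{La}). The first case left undecided is $n=3$, $m=5$. Here orientation matters. The cone over the Veronese surface $\R P^2\subset\Sp^4$ has a twisted calibration (\cite{Mu}), and Liu recently showed that it minimizes area modulo two (\cite{Liu}). For oriented submanifolds of codimension two, the usual way to exploit stability is to average the second variation over rotations of the normal plane. This is decisive for surfaces in $\R^4$ (\cite{Mi, LWZ}). For an oriented embedded minimal surface in $\Sp^4$ other than a great sphere, the argument of Bernstein and Ketover (\cite{BK}) gives a Jacobi eigenvalue below $-2$, whereas instability of the cone requires one below $-9/4$.

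In this paper, we settle the case $n=3$, $m=5$: every such calibrated cone is a plane (Theorem \ref{main}). No assumption is made on the genus, area or symmetry of the link. Consequently, $\R^6$ is the first Euclidean space containing a non-flat calibrated cone with smooth connected link. We also obtain a regularity theorem and a Bernstein theorem in codimension two, both with the sharp density threshold $2$. The proof starts from a second variation inequality for real currents. Convex duality turns it into a pointwise differential inequality on the link, and a $\mu$-bubble argument shows that this is incompatible with a trivial normal bundle unless the link is a great sphere. Real coefficients are essential to the first step. We do not decide whether the conclusion holds for cones that minimize only among integral currents.

\section{Preliminaries}

\subsection{Definitions}
Let $M$ be an oriented submanifold of codimension two in $\R^5$ or $\Sp^4$, with second fundamental form $A$. The shape operator in the normal direction $v$ will be written $A_v$. The normal bundle $NM$ is oriented, and $J$ will denote rotation by $\pi/2$ in its fibers. A local orthonormal frame $N_1$, $N_2=JN_1$ determines the connection form
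\[
\tau:=\langle\nabla^\perp N_1,N_2\rangle .
\]
The \emph{normal curvature form} $d\tau$ does not depend on the frame. We write $[D]$ for the current of integration over an oriented submanifold $D$, and $\Mass$ for mass. For the standard theory of currents we refer to \cite{Sim}.

\subsection{Minimal Surfaces in the Four-Sphere}
Let $\Sigma$ be a closed connected oriented surface, minimally immersed in $\Sp^4$, with area $|\Sigma|$, genus $\gamma$ and Gauss curvature $K$. Set
\[
F:=*d\tau,\qquad \kappa_\pm:=\tfrac14|A|^2\pm\tfrac12F .
\]
In an orthonormal tangent frame, the shape operators have the form
\[
A_{N_j}=\begin{pmatrix}\operatorname{Re}a_j&\operatorname{Im}a_j\\ \operatorname{Im}a_j&-\operatorname{Re}a_j\end{pmatrix},\qquad a_1,a_2\in\mathbb{C}.
\]
Then $|A|^2=2(|a_1|^2+|a_2|^2)$, and the Ricci equation gives $|F|=2|\operatorname{Im}(\bar a_1a_2)|$. Hence $\kappa_+$ and $\kappa_-$ are, in some order, the numbers $\frac12|a_1\pm ia_2|^2$. Together with the Gauss equation, this yields
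\begin{equation}\label{kappa}
\kappa_\pm\ge0,\qquad \kappa_++\kappa_-=1-K,\qquad 4\kappa_+\kappa_-=|a_1^2+a_2^2|^2 .
\end{equation}
The following facts are classical (see \cite{Ca, Br}).

\begin{lemma}\label{topology}
Suppose that $N\Sigma$ is trivial and $\Sigma$ is not totally geodesic.
\begin{enumerate}
\item We have $\int_\Sigma\kappa_+=\int_\Sigma\kappa_-=\frac12|\Sigma|+2\pi(\gamma-1)$.
\item We have $\gamma\ge1$. The function $\kappa_+\kappa_-$ has finitely many zeros, and it has none if $\gamma=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $N\Sigma$ is trivial, $\int_\Sigma F=0$. So (1) follows from \eqref{kappa} and the Gauss--Bonnet theorem.

By the Codazzi equation, the quartic differential $\langle A(\partial_z,\partial_z),A(\partial_z,\partial_z)\rangle\,dz^4$ is holomorphic, where the inner product is extended bilinearly. By \eqref{kappa}, its zeros are those of $\kappa_+\kappa_-$. Suppose it vanishes identically. Then so does one of the real analytic functions $\kappa_\pm$. By (1) both vanish, so $A\equiv0$, contrary to assumption. The differential therefore has exactly $8(\gamma-1)$ zeros, counted with multiplicity, which proves (2).
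\end{proof}

If $\Sigma$ is embedded, the Euler number of $N\Sigma$ is the self-intersection number of $\Sigma$. This is zero because $H_2(\Sp^4)=0$, so $N\Sigma$ is trivial.

\section{Calibrations}

By a \emph{cone with smooth link} we mean a current $C=\sum_jk_j[C(\Sigma_j)]$. Here the $\Sigma_j$ are finitely many disjoint, closed, connected, oriented, embedded submanifolds of $\Sp^{m-1}$ of the same dimension, $C(\Sigma_j):=\{rp:r>0,\ p\in\Sigma_j\}$, and the $k_j$ are positive integers. Let $C_1$ be the restriction of $C$ to the unit ball.

\begin{definition}\label{caldef}
The cone $C$ is \emph{calibrated} if $\Mass(C_1)\le\Mass(S)$ for every compactly supported real normal current $S$ with $\partial S=\partial C_1$.
\end{definition}

By the Hahn--Banach theorem, this holds exactly when there is a closed flat cochain of comass at most one whose value on $C_1$ is $\Mass(C_1)$ (see \cite{Fe}, Section 4). The relation with integral currents is as follows.

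\begin{theorem}[\cite{Fe}, 5.8]\label{federer}
The least mass of a real normal current with boundary $\partial C_1$ is the limit, as $k\to\infty$, of $k^{-1}$ times the least mass of an integral current with boundary $k\,\partial C_1$. In particular, $C$ is calibrated if and only if $kC$ is area-minimizing for every positive integer $k$.
\end{theorem}

Let $C$ be calibrated and let $D\subset C(\Sigma_j)$ be a compact smooth domain. Then
\begin{equation}\label{compare}
\vol(D)\le\Mass(S)
\end{equation}
for every compactly supported real normal current $S$ with $\partial S=\partial[D]$. To see this, rescale so that $D$ lies in the unit ball and compare $C_1$ with $C_1-[D]+S$. In particular, each $\Sigma_j$ is minimal. We will use Definition \ref{caldef} only through \eqref{compare}.

\section{Second Variation with Real Coefficients}

In this section, we derive an inequality that is not available for competitors with integer coefficients. The competitor is spread over the boundary of a thin tube around the cone, and it may wind around the tube at an arbitrary rate $\omega$. Its failure to close up is repaired by normal discs. It can be viewed as a continuous version of the multiple valued variations in \cite{St}, and of the variations on covering spaces in \cite{FS, LW}.

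\begin{proposition}\label{second}
Let $D\subset\R^5$ be a compact oriented three-dimensional minimal submanifold with boundary that satisfies \eqref{compare}. Then
\begin{equation}\label{secondineq}
\int_D|\nabla f|^2+f^2\Big(|\omega|^2+|d\tau+d\omega|-\tfrac12|A|^2\Big)\ge0
\end{equation}
for every smooth function $f$ supported in the interior of $D$ and every smooth $1$-form $\omega$ on $D$.
\end{proposition}

\begin{proof}
Let $E\subset ND$ be the closed unit disc bundle and let $E_\rho$ be the circle bundle of radius $\rho$. Both are oriented by taking the base first and the fiber second. Write a nonzero normal vector as $v=\rho(\cos t\,N_1+\sin t\,N_2)$. The $1$-form
\[
\alpha:=dt+\tau+\omega
\]
is independent of the frame, so it is defined on $E$ minus the zero section. Its exterior derivative is the pullback of $G:=d\tau+d\omega$. For $\epsilon>0$, let $\Phi:E\to\R^5$ be the map $\Phi(x,v):=x+\epsilon f(x)v$. We define a current $S$ by setting, for each $3$-form $\varphi$ on $\R^5$,
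\begin{equation}\label{competitor}
S(\varphi):=\frac1{2\pi}\int_{E_1}\Phi^*\varphi\wedge\alpha-\frac1{2\pi}\int_E\Phi^*\varphi\wedge G .
\end{equation}

We first check that $\partial S=\partial[D]$. If $\varphi$ is closed, then $d(\Phi^*\varphi\wedge\alpha)=-\Phi^*\varphi\wedge G$. The restriction of $\Phi^*\varphi$ to $E|_{\partial D}$ vanishes, since there $\Phi$ factors through the surface $\partial D$. Stokes' theorem gives
\[
\int_{E_1}\Phi^*\varphi\wedge\alpha-\int_{E_\rho}\Phi^*\varphi\wedge\alpha=\int_{E\cap\{|v|\ge\rho\}}\Phi^*\varphi\wedge G .
\]
As $\rho\to0$, the integral over $E_\rho$ tends to $2\pi\int_D\varphi$. Thus $S$ and $[D]$ agree on closed forms, and so they have the same boundary.

Next we estimate the mass of $S$. Let $\varphi$ have comass at most one. At $(x,v)\in E_1$, take an orthonormal basis $e_1,e_2,e_3$ of $T_xD$, and let $X_i$ be the lift of $e_i$ to $E_1$ with $\alpha(X_i)=0$. Along $E_1$ we have $\nabla^\perp v=(dt+\tau)Jv$, so
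\[
d\Phi(X_i)=e_i-\epsilon fA_ve_i+\epsilon\,df(e_i)\,v-\epsilon f\omega(e_i)\,Jv .
\]
Since $A_v$ is trace-free,
\begin{align*}
|(\Phi^*\varphi\wedge\alpha)(X_1,X_2,X_3,\partial_t)|&\le|d\Phi(X_1)\wedge d\Phi(X_2)\wedge d\Phi(X_3)|\\
&=1+\frac{\epsilon^2}2\big(|\nabla f|^2+f^2|\omega|^2-f^2|A_v|^2\big)+O(\epsilon^3).
\end{align*}
The average of $|A_v|^2$ over the unit circle is $\frac12|A|^2$.

For the second integral in \eqref{competitor}, note that every $2$-form in three dimensions is decomposable. We may thus choose the basis so that $G=|G|\,e^2\wedge e^3$ at $x$. If $X_1$ is the horizontal lift of $e_1$ for the normal connection, the absolute value of the integrand is
\[
|G|\,\big|\varphi\big(d\Phi(X_1),\epsilon fN_1,\epsilon fN_2\big)\big|\le\epsilon^2f^2|G|+O(\epsilon^3).
\]
Each fiber of $E$ has area $\pi$. Adding the two estimates, we obtain
\[
\Mass(S)\le\vol(D)+\frac{\epsilon^2}2\int_D\Big(|\nabla f|^2+f^2\big(|\omega|^2+|G|-\tfrac12|A|^2\big)\Big)+O(\epsilon^3).
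\]
Now \eqref{secondineq} follows from \eqref{compare} on letting $\epsilon\to0$.
\end{proof}

To pass to the link, we use variations of the critical homogeneity $(2-n)/2=-1/2$ with a logarithmic cutoff. Compare \cite{Si} and, for calibrated cones, \cite{DL}.

\begin{corollary}\label{linkcor}
Let $\Sigma$ be a component of the link of a three-dimensional calibrated cone in $\R^5$ with smooth link, and set $U:=\frac14-\frac12|A|^2$ on $\Sigma$. Then
\begin{equation}\label{link}
\int_\Sigma|\nabla f|^2+f^2\big(|\omega|^2+|F+*d\omega|+U\big)\ge0
\end{equation}
for all smooth functions $f$ and smooth $1$-forms $\omega$ on $\Sigma$.
\end{corollary}

\begin{proof}
Let $I$ be the integral in \eqref{link}. Pull $\omega$ back to $C(\Sigma)$ by radial projection. The normal connection of the cone is also pulled back from $\Sigma$, so each term in the parentheses in \eqref{secondineq} scales like $r^{-2}$. Let $\chi\in C_c^\infty(\R)$ be nonzero. Applying \eqref{secondineq} to the function $\chi(R^{-1}\log r)\,r^{-1/2}f$ gives
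\[
I\int_\R\chi^2+R^{-2}\int_\R(\chi')^2\int_\Sigma f^2\ge0 .
\]
Let $R\to\infty$.
\end{proof}

The next example shows that \eqref{link} alone does not force $\Sigma$ to be totally geodesic.

\begin{example}[Superminimal Surfaces]
Suppose that $\kappa_-\equiv0$, as happens for the immersed sphere covering the Veronese surface with a suitable orientation. Then $F=\frac12|A|^2$, so $|F+*d\omega|+U\ge *d\omega+\frac14$. Since
\[
\int_\Sigma f^2\,d\omega=-2\int_\Sigma f\,df\wedge\omega\ge-\int_\Sigma\big(|\nabla f|^2+f^2|\omega|^2\big),
\]
the inequality \eqref{link} holds. Immersed surfaces of this kind exist in every genus (\cite{Br}).
\end{example}

\section{Duality}

In this section and the next, $\Sigma$ is a closed connected oriented minimal surface immersed in $\Sp^4$ that satisfies \eqref{link}. We eliminate $\omega$ from \eqref{link} by writing $|y|=\sup_{|b|<1}by$. Let
\[
\mathcal{B}:=\{b\in C^\infty(\Sigma):|b|<1\}.
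\]
For $b\in\mathcal{B}$ and $f\in H^1(\Sigma)$, define
\begin{equation}\label{qb}
q_b(f):=\int_\Sigma|\nabla f|^2-\big|b\nabla f+\tfrac12f\nabla b\big|^2+(bF+U)f^2 .
\end{equation}
This is concave in $b$, and $q_b(|f|)=q_b(f)$. In terms of $\rho=f^2$, it reads
\begin{equation}\label{qrho}
q_b(\sqrt\rho)=\int_\Sigma(1-b^2)|\nabla\sqrt\rho|^2-\tfrac12b\langle\nabla b,\nabla\rho\rangle+\big(bF+U-\tfrac14|\nabla b|^2\big)\rho .
\end{equation}
If $\rho=\int f_a^2\,d\mu(a)$ for a positive measure $\mu$, then $|\nabla\sqrt\rho|^2\le\int|\nabla f_a|^2\,d\mu(a)$ by the Cauchy--Schwarz inequality. The other terms in \eqref{qrho} are linear in $\rho$, so
\begin{equation}\label{jensen}
q_b(\sqrt\rho)\le\int q_b(f_a)\,d\mu(a).
\end{equation}
In particular, $q_b(\sqrt\rho)$ is convex in $\rho$.

\begin{lemma}\label{sup}
For every $f\in H^1(\Sigma)$, we have $P(f):=\sup_{b\in\mathcal{B}}q_b(f)\ge0$.
\end{lemma}

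\begin{proof}
Suppose first that $f$ is smooth and positive. For $b$ in the closed unit ball of $L^\infty(\Sigma)$ and a smooth $1$-form $\omega$, set
\[
\Lambda(b,\omega):=\int_\Sigma|\nabla f|^2+f^2\big(|\omega|^2+b(F+*d\omega)+U\big).
\]
The ball is convex and weak-$*$ compact. The function $\Lambda$ is affine and weak-$*$ continuous in $b$, and it is convex in $\omega$. By Fan's minimax theorem (\cite{Fan}) and \eqref{link},
\[
\max_b\inf_\omega\Lambda(b,\omega)=\inf_\omega\max_b\Lambda(b,\omega)\ge0 .
\]
Let $b$ attain the maximum. Then $\Lambda(b,t\omega)\ge0$ for all $t\in\R$, and hence
\[
\Big(\int_\Sigma bf^2\,d\omega\Big)^2\le4\Lambda(b,0)\int_\Sigma f^2|\omega|^2\quad\text{for all }\omega .
\]
It follows that $bf^2\in H^1(\Sigma)$ and that
\[
\int_\Sigma\big|b\nabla f+\tfrac12f\nabla b\big|^2=\int_\Sigma\frac{|\nabla(bf^2)|^2}{4f^2}\le\Lambda(b,0).
\]
Thus $b\in H^1(\Sigma)$, and the integral \eqref{qb} is nonnegative for this $b$. For $0<t<1$, the functions $(1-t)e^{t\Delta}b$ lie in $\mathcal{B}$, and they converge to $b$ in $H^1$ as $t\to0$. So $P(f)\ge0$.

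Now let $f\in H^1(\Sigma)$ be arbitrary. Fix any smooth embedding of $\Sigma$ in some $\R^N$, with nearest point projection $\pi$. For small $a\in\R^N$, the map $\psi_a(x):=\pi(x+a)$ is a diffeomorphism of $\Sigma$ whose $C^1$ distance from the identity is $O(|a|)$. Set $f_a:=f\circ\psi_a$. We claim that
\begin{equation}\label{usc}
\limsup_{a\to0}P(f_a)\le P(f).
\end{equation}
Write $P(f)=\int_\Sigma(|\nabla f|^2+Uf^2)+P_0(f)$, where
\[
P_0(f):=\sup_{b\in\mathcal{B}}\int_\Sigma bFf^2-\big|b\nabla f+\tfrac12f\nabla b\big|^2\ \in[0,\infty).
\]
By a change of variables, $\int_\Sigma(|\nabla f_a|^2+Uf_a^2)$ tends to the same integral for $f$. Given $b\in\mathcal{B}$, let $\tilde b:=b\circ\psi_a^{-1}\in\mathcal{B}$. The same change of variables gives
\begin{align*}
\int_\Sigma bFf_a^2&\le\int_\Sigma\tilde bFf^2+c_0|a|\int_\Sigma f^2,\\
\int_\Sigma\big|b\nabla f_a+\tfrac12f_a\nabla b\big|^2&\ge(1-c_0|a|)\int_\Sigma\big|\tilde b\nabla f+\tfrac12f\nabla\tilde b\big|^2,
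\end{align*}
with $c_0$ independent of $b$. Therefore
\[
P_0(f_a)\le(1-c_0|a|)P_0(f)+c_0|a|\,(1+\max|F|)\int_\Sigma f^2,
\]
which proves \eqref{usc}.

Let $\eta_\epsilon\ge0$ be a standard mollifier on $\R^N$ and set
\[
\rho_\epsilon(x):=\epsilon+\int f_a(x)^2\eta_\epsilon(a)\,da=\epsilon+\int f(\pi(y))^2\eta_\epsilon(y-x)\,dy .
\]
This function is smooth and positive. By the first case and \eqref{jensen},
\[
0\le P(\sqrt{\rho_\epsilon})\le\epsilon P(1)+\int P(f_a)\,\eta_\epsilon(a)\,da .
\]
Letting $\epsilon\to0$ and using \eqref{usc}, we conclude that $P(f)\ge0$.
\end{proof}

At the cost of a small error $\sigma$, a single $b$ works for every $f$. We then pass from a positive quadratic form to a positive supersolution, as in \cite{FCS}.

\begin{proposition}\label{riccati}
Let $\sigma\in C^\infty(\Sigma)$ be positive almost everywhere. Then there are smooth functions $\theta:\Sigma\to(0,\pi)$ and $u:\Sigma\to\R$ such that, with
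\[
s:=\sin\theta,\qquad c:=\cos\theta,\qquad Z:=s\nabla u,\qquad W:=(1-c)\kappa_++(1+c)\kappa_-,
\]
we have
\begin{equation}\label{ric}
s\dv Z+\tfrac12|Z|^2+\tfrac12|\nabla\theta|^2+2W<\tfrac12+2\sigma\quad\text{on }\Sigma .
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal{P}\subset L^1(\Sigma)$ be the convex set of functions $\rho\ge0$ with $\sqrt\rho\in H^1(\Sigma)$ and $\int_\Sigma\rho=1$. For $b\in\mathcal{B}$, define a convex function on $\mathcal{P}$ by
\[
\mathcal{E}_b(\rho):=q_b(\sqrt\rho)+\tfrac12\int_\Sigma\sigma\rho .
\]
Since $\max|b|<1$, the form $q_b$ is uniformly elliptic. Rellich's theorem and weak lower semicontinuity show that the set $\{\mathcal{E}_b\le0\}$ is compact in $L^1(\Sigma)$. By Lemma \ref{sup}, the intersection of these sets over all $b\in\mathcal{B}$ is empty. Hence there are $b_1,\ldots,b_l\in\mathcal{B}$ with $\max_i\mathcal{E}_{b_i}>0$ on $\mathcal{P}$.

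It follows that the convex set
\[
\{y\in\R^l:\text{for some }\rho\in\mathcal{P},\ y_i\ge\mathcal{E}_{b_i}(\rho)\text{ for all }i\}
\]
is disjoint from the negative orthant. Separating the two by a hyperplane, we find $t_i\ge0$ with $\sum t_i=1$ and $\sum t_i\mathcal{E}_{b_i}\ge0$ on $\mathcal{P}$. Let $b:=\sum t_ib_i\in\mathcal{B}$. By concavity, $\mathcal{E}_b\ge0$ on $\mathcal{P}$, and so
\begin{equation}\label{positive}
q_b(f)+\int_\Sigma\sigma f^2\ge\tfrac12\int_\Sigma\sigma f^2>0\quad\text{for all nonzero }f\in H^1(\Sigma).
\end{equation}

Set $\theta:=\arccos b$. Then $bF+U=\frac14-W$. With $g:=f\sqrt s$, we also have
\[
|\nabla f|^2-\big|b\nabla f+\tfrac12f\nabla b\big|^2=\big|s\nabla f+\tfrac12cf\nabla\theta\big|^2-\tfrac14f^2|\nabla\theta|^2=s|\nabla g|^2-\frac{|\nabla\theta|^2}{4s}g^2 .
\]
So \eqref{positive} says that the form $\int_\Sigma s|\nabla g|^2+Vg^2$ is positive definite, where
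\[
V:=s^{-1}\big(\tfrac14+\sigma-W-\tfrac14|\nabla\theta|^2\big).
\]
Its first eigenfunction $g$ can be taken smooth and positive, and then $\dv(s\nabla g)<Vg$. Writing $g=e^{u/2}$ and multiplying by $2s/g$ gives \eqref{ric}.
\end{proof}

\section{Curves of Prescribed Curvature}

Here, we use \eqref{ric} to bound one of the integrals $\int_\Sigma\kappa_\pm$. The tool is a weighted version of Gromov's $\mu$-bubbles (\cite{Gr}; see also \cite{CL}). With $\theta$ and $u$ as in Proposition \ref{riccati}, define
\[
\mathscr{A}(\Omega):=\int_{\partial^*\Omega}e^u-\int_\Omega e^u\cot\theta
\]
for sets $\Omega\subset\Sigma$ of finite perimeter.

The choice of $\cot\theta$ comes from the following model. On a great sphere with two antipodal points removed, let $\theta$ be the distance from one of them and let $u=\sigma=0$. Then equality holds in \eqref{ric}, and every cap $\{\theta<t\}$ is critical for $\mathscr{A}$.

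\begin{lemma}\label{bubble}
If $\sigma\le\min(\kappa_+,\kappa_-)$, then $\mathscr{A}$ attains its minimum at $\emptyset$ or at $\Sigma$.
\end{lemma}

\begin{proof}
The surface $\Sigma$ is closed and the functions $u$ and $\cot\theta$ are smooth. By the standard compactness and regularity theory, there is a minimizer $\Omega$, and its boundary $\Gamma$ is a finite union of disjoint smooth closed curves. Since $\Sigma$ is connected, it suffices to show that $\Gamma$ is empty. Suppose it is not.

Let $T$ be a unit tangent and $\nu$ the outward unit normal of $\Gamma$, and let $k:=\langle\nabla_T\nu,T\rangle$. Subscripts $T$ and $\nu$ will denote components of $Z$ and directional derivatives of functions, and $u_{TT}$ is the second derivative of $u$ with respect to arc length. The first variation gives
\[
k+u_\nu=\cot\theta .
\]
The second variation with normal speed $\phi$ gives
\[
0\le\int_\Gamma e^u\Big(\phi_T^2+\big(\nabla^2u(\nu,\nu)-k^2-K+s^{-2}\theta_\nu\big)\phi^2\Big).
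\]
Using $\Delta u=u_{TT}+ku_\nu+\nabla^2u(\nu,\nu)$ and the first variation, we find
\[
\nabla^2u(\nu,\nu)-k^2=\Delta u-u_{TT}-k\cot\theta=\Delta u-u_{TT}+s^{-2}(cZ_\nu-c^2).
\]
Take $\phi:=e^{-u/2}\sqrt s$. Then $e^u\phi_T^2=\frac1{4s}(c\theta_T-Z_T)^2$, and integration by parts gives $-\int_\Gamma su_{TT}=\int_\Gamma s^{-1}c\,\theta_TZ_T$. Therefore $0\le\int_\Gamma s^{-1}I$, where
\[
I:=\tfrac14(c\theta_T+Z_T)^2+s^2\Delta u+cZ_\nu-c^2+\theta_\nu-s^2K .
\]

On the other hand, $s\dv Z=s^2\Delta u+c\langle\nabla\theta,Z\rangle$. So \eqref{ric} reads
\[
s^2\Delta u<\tfrac12+2\sigma-2W-c\langle\nabla\theta,Z\rangle-\tfrac12|Z|^2-\tfrac12|\nabla\theta|^2 .
\]
We substitute this into $I$. The tangential terms are
\[
\tfrac14(c\theta_T+Z_T)^2-c\theta_TZ_T-\tfrac12Z_T^2-\tfrac12\theta_T^2=-\tfrac14(c\theta_T+Z_T)^2-\tfrac12s^2\theta_T^2\le0 .
\]
With $y:=1-\theta_\nu$, the normal terms together with $\frac12-c^2$ are
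\[
\tfrac12-c^2+cZ_\nu+\theta_\nu-c\theta_\nu Z_\nu-\tfrac12Z_\nu^2-\tfrac12\theta_\nu^2=s^2-\tfrac12(Z_\nu-cy)^2-\tfrac12s^2y^2\le s^2 .
\]
By \eqref{kappa}, it follows that
\begin{align*}
I&<s^2(1-K)-2W+2\sigma\\
&=-(1-c)^2\kappa_+-(1+c)^2\kappa_-+2\sigma\\
&\le-2\min(\kappa_+,\kappa_-)+2\sigma\le0
\end{align*}
everywhere on $\Gamma$. This contradicts $0\le\int_\Gamma s^{-1}I$.
\end{proof}

\begin{proposition}\label{bound}
Let $0\le\delta\le\frac12$, and let $\sigma\in C^\infty(\Sigma)$ be positive almost everywhere with $\sigma+\delta^2\le\min(\kappa_+,\kappa_-)$. Then
\begin{equation}\label{boundineq}
\min\Big\{\int_\Sigma\kappa_+,\int_\Sigma\kappa_-\Big\}<\big(\tfrac12-\delta\big)|\Sigma|+\tfrac12\int_\Sigma(\sigma+\delta^2).
\end{equation}
\end{proposition}

\begin{proof}
Take $\theta$ and $u$ from Proposition \ref{riccati}, and apply Lemma \ref{bubble}. If $\Sigma$ minimizes $\mathscr{A}$, then $\mathscr{A}(\Sigma\setminus\Omega)\ge\mathscr{A}(\Sigma)$ for every $\Omega$, that is,
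\begin{equation}\label{iso}
\int_{\partial^*\Omega}e^u+\int_\Omega e^u\cot\theta\ge0 .
\end{equation}
If $\emptyset$ minimizes $\mathscr{A}$, then \eqref{iso} holds with $\pi-\theta$ in place of $\theta$. Replacing $\theta$ by $\pi-\theta$ and exchanging $\kappa_+$ with $\kappa_-$ changes neither \eqref{ric} nor the statement to be proved. We may therefore assume \eqref{iso}.

Let $h$ be a smooth positive function. Applying \eqref{iso} to the sets $\{h>t\}$ for $t>0$ and using the coarea formula, we get
\[
\int_\Sigma e^u\big(|\nabla h|+h\cot\theta\big)\ge0 .
\]
Choose $h:=e^{-u}\tan(\theta/2)$. Then $e^uh=s/(1+c)$ and $\nabla h=s^{-1}h(\nabla\theta-Z)$. With $Y:=|Z-\nabla\theta|$, the inequality becomes
\begin{equation}\label{one}
\int_\Sigma\frac{Y+c}{1+c}\ge0 .
\end{equation}

Next, divide \eqref{ric} by $2(1+c)$ and integrate. The gradient of $s/(1+c)$ is $\nabla\theta/(1+c)$, so an integration by parts gives
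\begin{equation}\label{two}
\int_\Sigma\frac{\frac14Y^2+W-\sigma-\frac14}{1+c}<0 .
\end{equation}
Set $\lambda:=\frac12-\delta\ge0$. Since $\frac14Y^2\ge\lambda Y-\lambda^2$, the inequalities \eqref{one} and \eqref{two} imply
\[
\int_\Sigma\frac{W-\sigma-(\frac14+\lambda^2+\lambda c)}{1+c}<0 .
\]
Now $\frac14+\lambda^2+\lambda c=\delta^2+\lambda(1+c)$. Recalling the definition of $W$, we arrive at
\[
\int_\Sigma\kappa_-<\lambda|\Sigma|+\int_\Sigma\frac{\sigma+\delta^2-(1-c)\kappa_+}{1+c}.
\]
Because $\kappa_+\ge\sigma+\delta^2$, the last integrand is at most $\frac{c}{1+c}(\sigma+\delta^2)\le\frac12(\sigma+\delta^2)$. This proves \eqref{boundineq}.
\end{proof}

\begin{theorem}\label{rigid}
Let $\Sigma$ be a closed connected oriented minimal surface immersed in $\Sp^4$. If $\Sigma$ satisfies \eqref{link} and $N\Sigma$ is trivial, then $\Sigma$ is totally geodesic.
\end{theorem}

\begin{proof}
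Suppose that $\Sigma$ is not totally geodesic. By Lemma \ref{topology}, $\gamma\ge1$ and the left-hand side of \eqref{boundineq} equals $\frac12|\Sigma|+2\pi(\gamma-1)$.

If $\gamma\ge2$, take $\delta:=0$ and
\[
\sigma:=\frac{\epsilon\,\kappa_+\kappa_-}{1+\kappa_++\kappa_-},\qquad 0<\epsilon<1 .
\]
This function is smooth and at most $\min(\kappa_+,\kappa_-)$, and it is positive outside a finite set by Lemma \ref{topology}. Proposition \ref{bound} gives $2\pi(\gamma-1)<\frac12\int_\Sigma\sigma$, which is false for small $\epsilon$.

If $\gamma=1$, then $\kappa_+$ and $\kappa_-$ are everywhere positive by Lemma \ref{topology}. Choose $0<\delta\le\frac12$ with $2\delta^2\le\min(\kappa_+,\kappa_-)$ on $\Sigma$, and take $\sigma:=\delta^2$. Proposition \ref{bound} gives $\frac12|\Sigma|<(\frac12-\delta+\delta^2)|\Sigma|$, which is again false.
\end{proof}

\section{Calibrated Cones of Codimension Two}

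We can now prove the main result.

\begin{theorem}\label{main}
Every three-dimensional calibrated cone in $\R^5$ with smooth link is a plane, possibly with multiplicity.
\end{theorem}

\begin{proof}
Each component of the link is an oriented embedded minimal surface, so its normal bundle is trivial. It satisfies \eqref{link} by Corollary \ref{linkcor}, and hence it is a great sphere by Theorem \ref{rigid}. Any two great $2$-spheres in $\Sp^4$ intersect, so there is only one component.
\end{proof}

\begin{corollary}
Let $C$ be a calibrated cone with smooth link in $\R^m$, where $m\le5$. Then either $C$ is a multiple of a linear subspace, or $C$ is a sum of complex lines in a four-dimensional subspace with an orthogonal complex structure.
\end{corollary}

\begin{proof}
We may regard $C$ as a cone in $\R^5$, where it is still calibrated because orthogonal projection does not increase mass. One-dimensional area-minimizing cones are lines. A two-dimensional one is a sum of planes that are complex for a single orthogonal complex structure on their span (\cite{Mo}), and this span has dimension $2$ or $4$. The three-dimensional case is Theorem \ref{main}, and the four-dimensional case is due to Simons (\cite{Si}).
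\end{proof}

In particular, for $m\le5$ a calibrated cone with smooth connected link is flat. This fails for $m=6$, as the special Lagrangian cone over a torus in \cite{HL} shows.

We close with the consequences for regularity. Their hypothesis holds for every integral current that minimizes mass among real currents.

\begin{corollary}\label{regularity}
Let $n\ge3$ and let $T$ be an $n$-dimensional locally integral current without boundary in a smooth Riemannian $(n+2)$-manifold. Suppose that $kT$ is area-minimizing for every positive integer $k$.
\begin{enumerate}
\item The set of singular points of $T$ with density less than $2$ is empty if $n=3$, and has Hausdorff dimension at most $n-4$ if $n\ge4$.
\item If $n=3$, the manifold is Euclidean $\R^5$, and $T\ne0$ has density less than $2$ at infinity, then $T$ is a plane.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $C\ne0$ be a three-dimensional locally integral cone without boundary in $\R^5$, with density less than $2$ at the vertex and with $kC$ area-minimizing for all $k$. We claim that $C$ is a plane of multiplicity one. A tangent cone to $C$ at a point of its support other than the vertex has the form $\R\times C'$, where $C'$ is a two-dimensional area-minimizing cone of density less than $2$. Since $C'$ is a sum of planes (\cite{Mo}), it is a single plane. By Allard's theorem (\cite{All}), $C$ has a smooth link. Theorems \ref{federer} and \ref{main} now prove the claim.

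Let $x$ be a point of the support of $T$ with density less than $2$, and suppose that some tangent cone at $x$ splits as $\R^{n-3}\times C$. Then $\R^{n-3}\times kC$ is a tangent cone of $kT$, so $kC$ is area-minimizing for every $k$ (\cite{Sim}, Sections 34 and 35). By the claim and Allard's theorem, $x$ is a regular point. The set of points at which no tangent cone splits off $\R^{n-3}$ is empty if $n=3$. For $n\ge4$ it has dimension at most $n-4$ by Almgren's stratification theorem (see \cite{Wh}). This proves (1).

For (2), apply the claim to a tangent cone at infinity. The density at infinity is then $1$, and the monotonicity formula shows that $T$ is a plane.
\end{proof}

The constant $2$ is sharp in both parts, as shown by $\R\times\{zw=0\}$ and $\R\times\{zw=1\}$ in $\R\times\mathbb{C}^2$. Both parts fail for minimizers modulo two, since the Veronese cone is such a minimizer (\cite{Liu}) and has density $3/2$.

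\end{document}
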